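# Lipschitz density for arbitrary targets, and Lipschitz fillings from Sobolev fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lipschitz maps are dense in $W^{1,p}(M,X)$ for every complete metric space $X$ when $p>\dim M$. In fact, every such Sobolev map becomes Lipschitz after a Lipschitz reparametrization that moves only a set of small measure. The range of $p$ is sharp. The proof rests on a theorem that turns fillings of bounded conformal energy into Lipschitz fillings. That theorem also shows that a complete quasiconvex space satisfies a quadratic isoperimetric inequality if and only if it is Lipschitz 1-connected, which answers a question stated by Lytchak, Wenger and Young.

## 1. Introduction

Throughout, $M$ is a compact connected Riemannian manifold of dimension $m$, possibly with boundary, and $\mathbb B^k$ is the closed unit ball, with boundary $\mathbb S^{k-1}$. For a metric space $X$ we consider the filling property

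> $(F_k)$ There is a constant $C$ such that every $L$-Lipschitz map $\mathbb S^{k-1}\to X$ extends to a $CL$-Lipschitz map $\mathbb B^k\to X$.

Property $(F_1)$ is quasiconvexity. A space is *Lipschitz $n$-connected* if it satisfies $(F_1),\dots,(F_{n+1})$.

### The density problem

Let $X$ be a complete metric space, isometrically embedded in a Banach space. Heinonen, Koskela, Shanmugalingam and Tyson [HKST1, Remark 6.9] asked when Lipschitz maps into $X$ are dense in $W^{1,p}(M,X)$. For closed manifold targets the answer is known [SU, Be, HL].

For $p=m$, Hajłasz [H1] proved density when $X$ is a compact Lipschitz neighborhood retract. He also showed that for $p=m\ge2$ density can fail, and that it is not a bi-Lipschitz invariant of $X$. He expected similar counterexamples for other exponents, and asked for positive results with $p\ne m$. Density can even depend on the embedding [H3].

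The positive results obtained since then assume regularity of the target. They cover certain Lipschitz polyhedra [H2], the Heisenberg group $\mathbb H^n$ when $m\le n$ [DHLT], and, more generally, Lipschitz $(m-1)$-connected targets [HS]. We show that above the critical exponent no assumption is needed.

**Theorem 1.** *Let $m<p<\infty$, let $X$ be any complete metric space, and let $u\in W^{1,p}(M,X)$ be continuous. For all large $\lambda$ there is a $C$-Lipschitz map $\phi_\lambda:M\to M$, homotopic to the identity, such that*
$$\operatorname{Lip}(u\circ\phi_\lambda)\le C\lambda,\qquad \lim_{\lambda\to\infty}\lambda^p\,|\{\phi_\lambda\ne \mathrm{id}\}|=0 .$$
*Here $C=C(M,p)$. Moreover $u\circ\phi_\lambda\to u$ in $W^{1,p}$. Thus Lipschitz maps are dense in $W^{1,p}(M,X)$, for every isometric embedding of $X$ in a Banach space.*

Together with the counterexamples in [BZ] and [H1], this gives a dichotomy: for closed $M$ with $m\geq2$, density holds for all complete targets if and only if $p>m$. Taking $X=\mathbb H^n$ answers [DHLT, Question 1.4] in the range $p>n+1$.

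For $p\le m$ we remove from the theorem of Hajłasz and Schikorra [HS], for manifold domains, all hypotheses in dimensions below $p$.

**Theorem 2.** *Let $1<p\le m$. If $X$ is complete and satisfies $(F_k)$ for the integers $k$ with $p\le k\le m$, then Lipschitz maps are dense in $W^{1,p}(M,X)$, for every isometric embedding.*

*The hypothesis $(F_m)$ cannot be dropped. For each $m\ge2$ there is a closed, Lipschitz $(m-2)$-connected subset $X$ of a Banach space such that density fails in $W^{1,p}(\mathbb B^m,X)$ for all $1\le p\le m$.*

We do not obtain a necessary and sufficient condition on an individual target when $p\le m$.

### Fillings

Both theorems rest on the following result.

**Theorem 3.** *Let $m\ge2$ and let $Z$ be complete and Lipschitz $(m-2)$-connected. Suppose that every $L$-Lipschitz map $\mathbb S^{m-1}\to Z$ is the trace of a map in $W^{1,m}(\mathbb B^m,Z)$ with a gradient bound $g$ satisfying $\|g\|_m\le AL$. Then $Z$ satisfies $(F_m)$, with a constant depending only on $m$, $A$ and the connectivity constants.*

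A space satisfies a *quadratic isoperimetric inequality* if every closed Lipschitz curve of length $\ell$ bounds a disc of area at most $C\ell^2$. One may use Lipschitz discs or $W^{1,2}$ discs.

Lipschitz 1-connected spaces satisfy such an inequality. The converse is stated as an open question in [LWY]; see also [Co]. The best general result I know, due to Lytchak, Wenger and Young [LWY], gives $\alpha$-Hölder fillings for every $\alpha<1$ in locally compact geodesic spaces. It strengthens a theorem of Papasoglu [Pa].

**Theorem 4.** *For a complete quasiconvex metric space $X$ the following are equivalent, quantitatively:*

1. *$X$ satisfies a quadratic isoperimetric inequality with $W^{1,2}$ discs;*
2. *$X$ satisfies a quadratic isoperimetric inequality with Lipschitz discs;*
3. *$X$ is Lipschitz 1-connected.*

In particular, the universal cover of a closed Riemannian manifold is Lipschitz 1-connected if and only if the fundamental group has at most quadratic Dehn function. Ahlfors 2-regular, linearly locally contractible geodesic 2-spheres satisfy (1), so they are Lipschitz 1-connected. This was also left open in [LWY].

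### Parametrizations

Images of supercritical Sobolev maps are known to share the tangent properties of Lipschitz images [BKV]. The two classes of sets in fact coincide.

**Corollary 5.** *Let $p>m$, and let $u$ be a map into a complete metric space with an upper gradient $g\in L^p$.*

*(a) If $u$ is defined on $[0,1]^m$, its image is the image of a $C\|g\|_p$-Lipschitz map on $[0,1]^m$.*

*(b) If $u$ is defined on $\mathbb B^m$ and is $L$-Lipschitz on $\mathbb S^{m-1}$, there is a $C$-Lipschitz map $\phi:\mathbb B^m\to\mathbb B^m$, equal to the identity on $\mathbb S^{m-1}$, with $\operatorname{Lip}(u\circ\phi)\le C(L+\|g\|_p)$.*

**Corollary 6.** *Let $E\subset\mathbb R^n$ be uniformly $d$-rectifiable in the sense of David and Semmes. There is $C$ such that each set $E\cap B(y,r)$ is contained in the image of a single $Cr$-Lipschitz map $[0,1]^d\to\mathbb R^n$.*

The definition of uniform rectifiability only asks such a map to cover a fixed fraction of $E\cap B(y,r)$.

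### Method

Lipschitz truncation of a Sobolev filling gives a Lipschitz filling with holes. Repeating this inside the holes multiplies the Lipschitz constant at every step. We avoid the loss by enlarging all the holes simultaneously, using the proximal map of an optimal transport potential. The enlarged holes are ellipsoids, and a finite rearrangement makes them round again. Theorems 1 and 2 follow by applying Theorem 3 to Euclidean space with a conformal metric built from the gradient of $u$.

Several ingredients have precedents. Lipschitz truncation is used as in [H1, HS]. Iterated filling of holes appears in [Pa, WY, LWY]. Proximal maps were recently used by Gáspár [Ga] to solve Laczkovich's problem. The averaging in Section 6 is in the style of Federer and Fleming.

## 2. Preliminaries

We write $\langle h\rangle_B$ for an average and $\mathcal M$ for the centered maximal operator.

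A Borel function $g$ is an *upper gradient* of $u$ if $d(u(\gamma(0)),u(\gamma(1)))\le\int_\gamma g$ for all rectifiable curves $\gamma$. If $X$ is a closed subset of a Banach space, $W^{1,p}(M,X)$ consists of the $X$-valued $L^p$ maps having a representative with an upper gradient in $L^p$. Distances are measured in the norm $\|u\|_p+\inf_g\|g\|_p$. By the Vitali–Carathéodory theorem, $g$ may be taken lower semicontinuous. If $p>m$, the representative is continuous.

Equivalently, $u$ is measurable and essentially separably valued, and there is $g\in L^p$ such that for each $y\in X$ we have $d(y,u)\in W^{1,p}$ and $|\nabla d(y,u)|\le g$ a.e. We call such a $g$ a *gradient bound*. See [HKST2, Chapter 7] for these facts.

We use three elementary observations.

**Gluing.** Let $K_i$ be convex bodies with disjoint interiors in a convex set $K$, and let $\partial K_i\subset Y_i\subset K_i$. A map that is $L$-Lipschitz on $K\setminus\bigcup\operatorname{int}K_i$ and on each $Y_i$ is $L$-Lipschitz on the union of these sets. To see this, cut a segment where it leaves the bodies containing its endpoints.

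**Grids.** Let $\sigma,\tau$ be faces of a cubical grid of mesh $\ell$, and let $x\in\sigma$, $y\in\tau$. If the faces are disjoint, then $|x-y|\ge\ell$. Otherwise the point $z\in\tau$ nearest to $x$ lies in $\sigma\cap\tau$, and $|x-z|,|y-z|\le|x-y|$.

**Averaging.** Let $\Omega$ be $\mathbb R^N$ or its open unit ball, let $x\neq y\in\overline\Omega$, and put $D=\Omega\cap B(x,2|x-y|)$. For Borel $h\ge0$, polar coordinates give
$$\frac1{|D|}\int_D\Big(\int_{[x,z]\cup[z,y]}h\,ds\Big)dz\le C\int_D h(\zeta)\big(|\zeta-x|^{1-N}+|\zeta-y|^{1-N}\big)\,d\zeta. \tag{2.1}$$

We also need the classical extension over Whitney skeleta [Al, JLS], one dimension at a time. Let $G\subset\mathbb R^N$ be closed and nonempty. Decompose its complement into dyadic Whitney cubes $Q$, with $\operatorname{diam}Q\le\operatorname{dist}(Q,G)\le4\operatorname{diam}Q$. Let $P\supset G$ be a closed set that contains every face of a Whitney cube whose relative interior it meets. Let $P_k$ be the union of $G$ and those faces of dimension at most $k$ that lie in $P$.

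**Lemma 2.1.** *Every $L$-Lipschitz map $G\to Y$ extends to a $CL$-Lipschitz map on $P_0$. If $Y$ satisfies $(F_k)$, every $L$-Lipschitz map $P_{k-1}\to Y$ extends to a $CL$-Lipschitz map on $P_k$. Here $C$ depends only on $N$ and the constant in $(F_k)$.*

*Proof.* A vertex $x$ is at distance at least $c\operatorname{dist}(x,G)$ from all other points of $P_0$. Sending vertices to nearest points of $G$ therefore gives a $C$-Lipschitz retraction $P_0\to G$. This proves the first claim.

Let $x\in P_k\setminus P_{k-1}$. Take a smallest Whitney cube containing $x$, of side $\ell$, and let $\sigma$ be its face whose relative interior $\sigma^\circ$ contains $x$. Then $\sigma\subset P$. We have $\dim\sigma\ge k$ because $x\notin P_{k-1}$, and $\dim\sigma\le k$ because $x$ lies in a $k$-face of a dyadic cube of side at least $\ell$.

No Whitney cube of side less than $\ell$ meets $\sigma^\circ$. Otherwise its ancestor $\hat Q$ of side $\ell$ would contain $\sigma$. The Whitney cubes covering $\operatorname{int}\hat Q$ near $x$ would then be proper subcubes of $\hat Q$, and one of them would contain $x$.

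Hence every Whitney face meeting $\sigma^\circ$ contains $\sigma$. In particular, the sets $\sigma^\circ$ obtained in this way partition $P_k\setminus P_{k-1}$.

Subdivide the Whitney cubes within distance $\ell/2$ of $\sigma$ into a common dyadic grid of mesh $c\ell$. Each point of $P_k\setminus\sigma$ within that distance lies in a grid face missing $\sigma^\circ$. The grid observation gives
$$\operatorname{dist}(x',\partial\sigma)\le C|x'-y|\qquad(x'\in\sigma,\ y\in P_k\setminus\sigma).$$
Extend the map over each $\sigma$ by $(F_k)$. To compare points not lying in a common $\sigma$, move them to nearest points of the boundaries of their faces and use this inequality. ∎

## 3. Inflating holes

In Sections 3 and 4, $\mathbb B=\mathbb B^m$ and $\mathbb S=\mathbb S^{m-1}$.

**Lemma 3.1.** *Let $B_i=\overline B(x_i,r_i)$ be a nonempty, at most countable family of disjoint balls in $\operatorname{int}\mathbb B$. Let $T\ge1$ be an integer with $\sum_i(Tr_i)^m\le1$. Then there are disjoint ellipsoids $E_i=A_i(\mathbb B)\subset\operatorname{int}\mathbb B$ and a $C(m,T)$-Lipschitz map*
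$$\Phi:\mathbb B\setminus\bigcup\operatorname{int}E_i\longrightarrow\mathbb B\setminus\bigcup\operatorname{int}B_i$$
*with the following properties.*

1. *$A_i(z)=a_i+\frac{r_i}6S_iz$, where $S_i$ is symmetric, has eigenvalues in $\{1,2,\dots,T^m\}$, and satisfies $\det S_i\ge(T/m)^m$.*
2. *For $\theta\in\mathbb S$, we have $\Phi(\theta)=\theta$ and $\Phi(A_i\theta)=x_i+r_i\theta$.*

*Proof.* **Step 1: a monotone map with large fibres.** Put $\nu_i=r_i^m/\sum_jr_j^m$, so that $\nu_i\ge(Tr_i)^m$. By Brenier's theorem [Br], there is a convex function $\psi$ on $\operatorname{int}\mathbb B$ whose gradient pushes normalized Lebesgue measure to $\sum\nu_i\delta_{x_i}$. The function
$$\varphi(x)=\sup_{|v|<1}\{x\cdot v-\psi(v)\}$$
is finite, convex and 1-Lipschitz on $\mathbb R^m$. If $\nabla\psi(v)=x_i$, then $v\in\partial\varphi(x_i)$. So $\partial\varphi(x_i)$ is a convex body of volume at least $(Tr_i)^m|\mathbb B|$.

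Let $R(y)$ be the minimizer of $x\mapsto\varphi(x)+\frac12|x-y|^2$. Then $R(y)=x$ if and only if $y-x\in\partial\varphi(x)$. Since $\partial\varphi$ is monotone and takes values in $\mathbb B$,
$$(R(y)-R(y'))\cdot(y-y')\ge|R(y)-R(y')|^2,\qquad |R(y)-y|\le1. \tag{3.1}$$
In particular $R$ is 1-Lipschitz. It equals $x_i$ on the convex body $K_i=x_i+\partial\varphi(x_i)$.

**Step 2: the ellipsoids.** By John's theorem, $K_i$ contains an ellipsoid with some center $y_i$ and semiaxes $r_ib_1,\dots,r_ib_m$, where $\prod b_j\ge(T/m)^m$. Let $S_i$ have the same principal directions and the eigenvalues
$$n_j=\min\{\lceil b_j\rceil,T^m\}.$$
Either $n_j\ge b_j$ for all $j$, or some $n_j$ equals $T^m$. In both cases $\det S_i\ge(T/m)^m$.

Since $n_j\le b_j+1$, the point $y_i+r_iS_iz$ is within $r_i|z|$ of $K_i$ when $|z|\le1$. Hence
$$|R(y_i+r_iS_iz)-x_i|\le r_i|z|\qquad(|z|\le1). \tag{3.2}$$

**Step 3: modification over one ball.** Fix $i$. Translate domain and target separately, and rescale both, so that $x_i=y_i=0$ and $r_i=1$. Write $S=S_i$ and $s(y)=|S^{-1}y|$. Then $R(y)\cdot y\ge0$ by (3.1), and $|R|\le s$ on $\{s\le1\}$ by (3.2).

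On $W=\{s\ge\frac12,\ |R|\le1\}$ define
$$V(y)=\min\{1,2s(y)-1\}\,R(y)+(1-|R(y)|)\frac{S^{-1}y}{s(y)} .$$
This map is Lipschitz with an absolute constant. We claim that $|V|\ge T^{-m}/10$.

The eigenvalues of $S$ lie in $[1,T^m]$, so $S^{-1}y\cdot y\ge s(y)^2\ge T^{-m}s(y)|y|$. Therefore
$$V(y)\cdot\frac{y}{|y|}\ge T^{-m}(1-|R(y)|).$$
This proves the claim where $|R|\le9/10$. Where $|R|\ge9/10$ we have $s\ge9/10$, and so $|V|\ge\frac45\cdot\frac9{10}-\frac1{10}>\frac12$.

Now define
$$R_i(y)=\begin{cases}2S^{-1}y,& s(y)\le\frac12,\\ V(y)/|V(y)|,& y\in W,\\ R(y),& |R(y)|\ge1.\end{cases}$$
The formulas agree where $s=\frac12$. They also agree where $|R|=1$, because there $s\ge1$. The three closed sets cover $\mathbb R^m$, so $R_i$ is $C(m,T)$-Lipschitz.

**Step 4: assembly.** Return to the original coordinates. Each $R_i$ differs from $R$ only in $U_i=R^{-1}(\operatorname{int}B_i)$. These sets are disjoint and lie in $\{|y|<2\}$. Put
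$$\tilde R=R+\sum_i(R_i-R).$$
At any two points, at most two summands are nonzero in total, so $\tilde R$ is $C(m,T)$-Lipschitz.

By (3.2), the ellipsoid $y_i+\frac12r_iS_i\mathbb B$ lies in $U_i$. The map $\tilde R$ sends $y_i+\frac12r_iS_i\theta$ to $x_i+r_i\theta$. Outside the interiors of these ellipsoids it avoids $\bigcup\operatorname{int}B_i$.

On $2\le|y|\le3$ replace $\tilde R(y)=R(y)$ by $R(y)+(|y|-2)(y-R(y))$. This point is within distance 1 of $y$, so it has norm at least 1. It equals $y$ when $|y|=3$. Finally, postcompose with the nearest point retraction onto $\mathbb B$ and precompose with $y\mapsto3y$. The result is $\Phi$. ∎

## 4. Proof of Theorem 3

In this section constants depend only on the constants in Theorem 3, unless indicated. The hypotheses are invariant under rescaling the metric of $Z$.

A *perforated extension* of $f:\mathbb S\to Z$ is a Lipschitz extension $F$ to $\mathbb B\setminus\bigcup\operatorname{int}B_i$, where the *holes* $B_i=\overline B(x_i,r_i)$ are disjoint balls in $\operatorname{int}\mathbb B$. The *size* of the hole $B_i$ is the Lipschitz constant of $\theta\mapsto F(x_i+r_i\theta)$ on $\mathbb S$.

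**Lemma 4.1.** *There is a constant $C_0$, and for each $\varepsilon\in(0,1)$ a constant $\Lambda(\varepsilon)$, such that every 1-Lipschitz $f:\mathbb S\to Z$ has both of the following.*

*(a) A $\lambda$-Lipschitz perforated extension with $\sum(\lambda r_i)^m\le\varepsilon^m$, for some integer $1\le\lambda\le\Lambda(\varepsilon)$.*

*(b) A $\Lambda(\varepsilon)$-Lipschitz perforated extension with finitely many holes $D_j$, of sizes at most $s_j$, where*
$$0<s_j\le\varepsilon,\qquad \sum s_j^m\le C_0^m.$$
*The family $(D_j,s_j)_j$ belongs to a finite list that does not depend on $f$.*

*Proof.* Put a rescaled Sobolev filling of $f$ on $\frac12\mathbb B$, and extend it by $f(x/|x|)$ to a map $u:\mathbb R^m\to Z$. It has a gradient bound $g$ that equals 2 outside $\frac12\mathbb B$ and satisfies $\|g\|_{L^m(\mathbb B)}\le C$.

Apply the standard pointwise maximal inequality to $d(y,u)$, for $y$ in a countable dense subset of the essential image. We obtain
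$$d(u(x),u(x'))\le|x-x'|\,(h(x)+h(x'))\qquad(x\ne x'), \tag{4.1}$$
where $h=1+C\mathcal Mg$, redefined to be $\infty$ on a null subset of $\frac12\mathbb B$. Let $I=[-1,1]^m$. Then $\int_Ih^m\le C$, because $m>1$, and $h\le C_1$ on $\partial I$.

Let $\eta$ be a small constant multiple of $\varepsilon$. Since
$$\sum_{j\ge0}2^{jm}|I\cap\{h>2^j\}|\le C\int_Ih^m\le C,$$
there is $t\ge C_1$, bounded above in terms of $\eta$, with $t^m|I\cap\{h>t\}|\le\eta^m$.

Let $G$ be the closure of $I\cap\{h\le t\}$. It contains $\partial I$. By (4.1) and completeness, the restriction of $u$ to $I\cap\{h\le t\}$ extends to a $2t$-Lipschitz map on $G$. Let $Q_i$ be the Whitney cubes of $I\setminus G$, with sides $\ell_i$. Lemma 2.1 gives a further extension
$$F:I\setminus\bigcup\operatorname{int}Q_i\to Z,\qquad \operatorname{Lip}F\le Ct,\qquad\sum(t\ell_i)^m\le\eta^m. \tag{4.2}$$

We turn such a map into a perforated extension as follows. In each cube, take as hole the concentric ball whose radius is a quarter of the side. On the rest of the cube, extend by radial projection onto the boundary of the cube. On $m\mathbb B\setminus I$ use $u$. Then rescale $m\mathbb B$ to $\mathbb B$. By gluing, Lipschitz constants grow by at most a constant factor. Applied to (4.2), this proves (a).

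For (b), choose a power of two $\ell$ with $\eta/2<t\ell\le\eta$. Tile $I$ by the cubes $Q_i$ with $\ell_i>\ell$, called *large tiles*, and by the remaining dyadic cubes of side $\ell$, called *small tiles*. The union $K$ of the boundaries of the tiles is an $(m-1)$-dimensional subcomplex of the grid of mesh $\ell$. Since dyadic cubes are nested, $K$ lies in the domain of $F$.

To each vertex $v$ of $K$ we attach a number $a(v)\le t$ and a point $v^*$.

- If $v\in\partial I$, put $a(v)=C_1$ and $v^*=v$.
- Otherwise put $a(v)=\min\{t,\,2\inf_{B(v,\ell)}h\}$. If $a(v)<t$, choose $v^*\in B(v,\ell)$ with $h(v^*)\le a(v)$. If $a(v)=t$, put $v^*=v$.

For each edge $[v,v']$ of $K$,
$$d(F(v^*),F(v'^*))\le C\ell\max\{a(v),a(v')\}.$$
This follows from (4.2) if the maximum is $t$, and from (4.1) otherwise.

Set $F'=u$ on $\partial I$ and $F'(v)=F(v^*)$ at vertices. Extend over the other faces of $K$ using $(F_1),\dots,(F_{m-1})$. By induction and the grid observation, $F'$ is $C\max_{v\in\sigma}a(v)$-Lipschitz on each face $\sigma$. It is also within $Ct\ell$ of $F$. By the grid observation again, it is $Ct$-Lipschitz on $K$.

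Turn $F'$ into a perforated extension as above. A large tile $Q_i$ gives a hole of size at most $Ct\ell_i$. A small tile $Q$ gives a hole of size at most $C\ell\max_{v\in Q}a(v)$. All these bounds are at most $C\eta$, and the sum of their $m$-th powers is at most
$$C\eta^m+C\ell^m\sum_va(v)^m\le C+C\int_Ih^m\le C.$$
Round each bound up to a multiple $s_j$ of $\ell$. There are at most $(2/\ell)^m$ tiles, so the estimates persist. Since $\ell$ is bounded below in terms of $\varepsilon$, only finitely many families $(D_j,s_j)_j$ can occur. ∎

**Proposition 4.2.** *There is a constant $\Lambda$ such that every 1-Lipschitz $f:\mathbb S\to Z$ has a $\Lambda$-Lipschitz perforated extension whose holes have radius at most $\frac12$, and which is 1-Lipschitz on the boundary of each hole.*

*Proof.* Fix an integer $\kappa>\max\{1,24mC_0\}$. Apply Lemma 4.1(a) with $\varepsilon=1/\kappa$ to obtain $F$, $\lambda$ and holes $B_i$. If there are no holes, we are done. Otherwise apply Lemma 3.1 with $T=\kappa\lambda$. Only finitely many values of $\lambda$ and $T$ are possible. So $F\circ\Phi$ is an extension of $f$ to $\mathbb B\setminus\bigcup\operatorname{int}E_i$ with uniformly bounded Lipschitz constant.

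Fix $i$. Rescale both the domain and $Z$ by $6/r_i$, and choose orthonormal coordinates along the axes of $E_i$. Then $E_i$ becomes $E=S\mathbb B$, where $S$ is diagonal with entries in $\{1,\dots,T^m\}$. The map on $\partial E$ becomes $f_i\circ S^{-1}$, where $f_i:\mathbb S\to Z$ is $6\lambda$-Lipschitz.

Apply Lemma 4.1(b), rescaled, to $f_i$ with $\varepsilon=1/(24\lambda)$. We get a perforated extension $F_i$ with uniformly bounded Lipschitz constant. Its holes $D_j$ have sizes at most $\rho_j=6\lambda s_j$, where
$$\rho_j\le\tfrac14,\qquad\sum_j\rho_j^m\le(6\lambda C_0)^m<\Big(\frac T{4m}\Big)^m\le4^{-m}\det S. \tag{4.3}$$

Order the $\rho_j$ decreasingly. Successively choose centers $c_j\in\frac12E$ outside the balls $\overline B(c_k,2\rho_k)$, $k<j$. This is possible because, by (4.3), those balls have total volume less than $|\frac12E|$. The balls $D_j'=\overline B(c_j,\rho_j)$ are disjoint. They lie in $\frac34E$, since $\mathbb B\subset E$.

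As $m\ge2$, the disc theorem [Hi, Chapter 8, §3] gives a diffeomorphism $\Psi:E\to\mathbb B$ that equals $S^{-1}$ near $\partial E$ and maps each $D_j'$ onto $D_j$ by a dilation and translation. There are only finitely many possibilities for $\lambda$, $S$ and $(D_j,s_j)_j$. Fix the centers and $\Psi$ once for each possibility. Then $\operatorname{Lip}\Psi$ is uniformly bounded.

The map $F_i\circ\Psi$ has the required values on $\partial E$. On $\partial D'_j$ its Lipschitz constant is the size of $D_j$ divided by $\rho_j$, hence at most 1. Undo the rescaling and glue these maps to $F\circ\Phi$. The new holes have radii $\rho_jr_i/6<\frac12$. ∎

*Proof of Theorem 3.* We may assume that $f$ is 1-Lipschitz. Apply Proposition 4.2, then apply it again in each hole, and continue. In each hole we rescale domain and target by the same factor, so every new piece is $\Lambda$-Lipschitz.

By gluing, after $n$ steps we have a $\Lambda$-Lipschitz perforated extension with holes of radius at most $2^{-n}$. These maps extend one another, and the union of their domains is dense in $\mathbb B$. Since $Z$ is complete, they determine a $\Lambda$-Lipschitz extension of $f$ to $\mathbb B$. ∎

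## 5. Proof of Theorem 4

The implications (3)⇒(2)⇒(1) are standard [LWY]. Assume (1). By Theorem 3, it suffices to fill each 1-Lipschitz curve $c:\mathbb S^1\to X$ with uniformly bounded energy. For proper spaces such an energy inequality is due to Lytchak and Wenger [LW]. We give a direct argument in the spirit of Morrey's lemma; compare [FW].

We recall the definition of area from [LWY, §2]. A map $v\in W^{1,2}(\mathbb B^2,X)$ has an approximate metric derivative $s_z$ at almost every $z$. This is a seminorm, and $\|s_z\|=\max_{|\xi|=1}s_z(\xi)$ belongs to $L^2$. For each $y\in X$, the differential of $d(y,v)$ is bounded by $s_z$ almost everywhere. The area is $\int J(s_z)\,dz$, where $J(s)=\pi/|\{s\le1\}|$.

By (1), there is such a $v$ with area at most $C$ and with $v(z)=c(z/|z|)$ on the annulus $\mathcal A=\{\frac12<|z|<1\}$. We define Euclidean norms $e_z$. On $\mathcal A$ put $e_z=2|\cdot|$. For $|z|<\frac12$, let the unit ball of $e_z$ be the John ellipse of the unit ball of
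$$s_z+\delta(1+\|s_z\|)\,|\cdot| .$$
These norms depend measurably on $z$, dominate $s_z$, and have eccentricity bounded in terms of $\delta$. By dominated convergence, for small $\delta$ we have
$$\int J(e_z)\,dz\le2(\operatorname{Area}(v)+1)+4\pi\le C.$$

By the measurable Riemann mapping theorem [AIM], there is a quasiconformal self-homeomorphism $\varphi$ of the disc, with $\varphi(0)=0$, such that
$$e_{\varphi(z)}(D\varphi(z)\xi)=g(z)|\xi|\quad\text{a.e.}$$
for some function $g$. By change of variables, $\int g^2=\int J(e_z)\le C$. Quasiconformal maps preserve null sets and $W^{1,2}_{\rm loc}$, and the chain rule holds. So $v\circ\varphi$ is a Sobolev map with gradient bound $g$.

The map $\psi=\varphi^{-1}$ is conformal and nonzero on $\mathcal A$. By reflection it extends to a univalent holomorphic function on $\{\frac12<|z|<2\}$. By Koebe's distortion theorem, the values of $|\psi'|$ on $\mathbb S^1$ are comparable, with an absolute constant. Their mean is 1. Hence $\psi|_{\mathbb S^1}$ and its radial extension $\hat\psi$ are bi-Lipschitz with an absolute constant.

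The map $v\circ\varphi\circ\hat\psi$ has trace $c$ and a gradient bound of $L^2$ norm at most $C$. ∎

## 6. Conformal deformations of Euclidean space

Let $q>1$ and $w_0>0$. Let $w:\mathbb R^N\to[w_0,\infty]$ be a Borel function such that
$$\langle w^q\rangle_B\le A\inf_Bw^q<\infty\quad\text{for every ball }B. \tag{6.1}$$
The infimum is taken over all points of $B$.

Our examples are $w=(\mathcal Mh)^{1/p}$, where $p>q$, $h\ge w_0^p$ and $\mathcal Mh<\infty$ a.e. For these, (6.1) holds with $A=A(N,p,q)$, by the argument of Coifman and Rochberg [CR]. Indeed, let $x\in B$. Then $\mathcal M(h1_{\mathbb R^N\setminus3B})\le C\mathcal Mh(x)$ throughout $B$, and Kolmogorov's inequality gives
$$\big\langle\mathcal M(h1_{3B})^{q/p}\big\rangle_B\le C\langle h\rangle_{3B}^{q/p}\le C\,\mathcal Mh(x)^{q/p}.$$

Define $d_w(x,y)=\inf_\gamma\int_\gamma w\,ds$, over rectifiable curves from $x$ to $y$. Condition (6.1) gives $\mathcal Mw\le Cw$ everywhere. Hence, by (2.1),
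$$w_0|x-y|\le d_w(x,y)\le C|x-y|\,(w(x)+w(y)). \tag{6.2}$$
Let $Z_w$ be the set of points at finite $d_w$-distance from $\{w<\infty\}$, with the metric $d_w$. It is a length space. It is also complete: a rapidly converging subsequence of a Cauchy sequence lies on a curve of finite $w$-length, and the Euclidean endpoint of that curve is its limit.

**Theorem 6.1.** *The space $Z_w$ satisfies $(F_k)$ for every integer $1\le k<q$, with constants depending only on $N$, $q$ and $A$.*

*Proof.* Length spaces satisfy $(F_1)$. Let $2\le k<q$, and assume the lower-dimensional cases. We verify the hypothesis of Theorem 3. After multiplying $w$ by a constant, it suffices to consider a 1-Lipschitz map $f:\mathbb S^{k-1}\to Z_w$.

**A set-valued extension.** Write $B_w(y,r)$ for closed balls of $Z_w$, and fix $y_0$ in the image of $f$. For $z=(1-t)\xi$ with $|\xi|=1$, put
$$\Sigma(z)=\begin{cases}B_w(f(\xi),4t),&0\le t\le\frac12,\\ B_w(f(\xi),4t)\cup B_w(y_0,20t-10),&\frac12\le t\le\frac34,\\ B_w(y_0,5),&\frac34\le t\le1.\end{cases}$$
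The formulas match because the image of $f$ has diameter at most 2. In a length space, the Hausdorff distance between two balls is at most the distance between their centers plus the difference of their radii. So $\Sigma$ is 20-Lipschitz for the Hausdorff distance of $d_w$.

Define $c:\mathbb B^k\to\mathbb R^N$ and $\rho:\mathbb B^k\to[0,\infty)$ by
$$c_j(z)=\sup_{y\in\Sigma(z)}y_j,\qquad \rho(z)=\sum_{j=1}^N\Big(\sup_{y\in\Sigma(z)}y_j-\inf_{y\in\Sigma(z)}y_j\Big).$$
These functions are Lipschitz, and $\Sigma(z)$ lies in the Euclidean ball $\overline B(c(z),\rho(z))$. On the boundary, $c=f$ and $\rho=0$. In the interior, $\rho>0$.

For interior $z$ let $\mu(z)=\inf_{B(c(z),2\rho(z))}w$. A curve starting in $\Sigma(z)$ with $w$-length less than $w_0\rho(z)$ stays in this ball. Thus, for $z'$ near $z$, the Euclidean Hausdorff distance between $\Sigma(z)$ and $\Sigma(z')$ is at most $21|z-z'|/\mu(z)$. Therefore the pointwise Lipschitz constants of $c$ and $\rho$ at $z$ are at most $C/\mu(z)$.

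**Averaging.** For $a\in B(0,2)\subset\mathbb R^N$, put
$$H_a(z)=c(z)+\rho(z)a,\qquad g_a(z)=C\,\frac{w(H_a(z))}{\mu(z)}.$$
Then $H_a$ is a Euclidean Lipschitz extension of $f$. For every rectifiable curve $\gamma$ lying in the open ball, except possibly for its endpoints,
$$\int_{H_a\circ\gamma}w\le\int_\gamma g_a. \tag{6.3}$$
For fixed interior $z$, as $a$ ranges over $B(0,2)$, the point $H_a(z)$ is uniformly distributed in $B(c(z),2\rho(z))$. By (6.1), the average of $g_a(z)^q$ over $a$ is at most $C$. By Fubini's theorem we can fix $a$ with $\|g_a\|_q\le C$.

Since $q>k$, inequalities (6.3) and (2.1), together with Hölder's inequality, give
$$d_w(H_a(z),H_a(z'))\le C|z-z'|^{1-k/q}\qquad(z,z'\in\mathbb B^k).$$
So $H_a$ is a continuous map into $Z_w$ extending $f$. By (6.3), $g_a$ is an upper gradient in the open ball, and $\|g_a\|_k\le C$. Theorem 3 now gives $(F_k)$. ∎

## 7. Proofs of Theorems 1 and 2

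Let $1<p<\infty$, and let $u:M\to X$ have a lower semicontinuous upper gradient $g\in L^p$. For $\lambda>0$ put
$$G_\lambda=\{x\in M:\mathcal M(g^p)(x)\le\lambda^p\}.$$
This set is closed. The weak type inequality gives
$$\lambda^p|M\setminus G_\lambda|\le C\int_{\{g^p>\lambda^p/2\}}g^p\longrightarrow0\qquad(\lambda\to\infty). \tag{7.1}$$
In particular, $G_\lambda$ is $\eta$-dense in $M$ as soon as $\lambda\ge C(\eta)\|g\|_p$.

To apply Lemma 2.1, triangulate $M$ and realize the triangulation as a subcomplex of the standard simplex in some $\mathbb R^{N'}$. The map $x\mapsto x/\max_jx_j$ then identifies $M$, in a bi-Lipschitz way, with a union $P$ of $m$-faces of $[0,1]^{N'}$. Take $G=G_\lambda$. Whitney cubes meeting $P$ have side at most 1, so $P$ satisfies the hypothesis of Lemma 2.1. We obtain skeleta
$$G_\lambda\subset M_0\subset\dots\subset M_m=M.$$

**Proposition 7.1.** *Let $k$ be the largest integer with $k<p$ and $k\le m$. There is $C=C(M,p)$ with the following property. For $\lambda\ge C\|g\|_p$ there is a $C$-Lipschitz map $\phi_\lambda:M_k\to M$, equal to the identity on $G_\lambda$ and homotopic to the inclusion, such that $u\circ\phi_\lambda$ is $C\lambda$-Lipschitz.*

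*Proof.* Embed $M$, or its double if it has boundary, smoothly in some $\mathbb R^N$. Riemannian and Euclidean distances on $M$ are comparable. For small $\delta$, the open $2\delta$-neighborhood $U$ of $M$ has a Lipschitz retraction $\pi:U\to M$: take the tubular projection, followed if necessary by the folding of the double. Fubini's theorem in tubular coordinates gives
$$\int_{U\cap B(x,r)}(g\circ\pi)^p\le Cr^{N-m}\int_{B_M(x,Cr)}g^p\qquad(x\in M,\ r>0). \tag{7.2}$$

On $\mathbb R^N$ define
$$w=\Big(\mathcal M\big(\lambda^p+(g\circ\pi)^p1_U\big)\Big)^{1/p}.$$
Then $w\ge\lambda$. By lower semicontinuity, $w\ge g\circ\pi$ everywhere on $U$. By (7.2), $w\le C\lambda$ on $G_\lambda$.

Fix $q\in(k,p)$. Condition (6.1) holds with a constant independent of $g$ and $\lambda$. By (6.2), the inclusion $G_\lambda\to Z_w$ is $C\lambda$-Lipschitz. By Theorem 6.1 and Lemma 2.1, it extends to a $C\lambda$-Lipschitz map
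$$\psi:M_k\to Z_w.$$

Since $w\ge\lambda$, the map $\psi$ is $C$-Lipschitz as a map into $\mathbb R^N$. Thus $|\psi(x)-x|\le C\operatorname{dist}(x,G_\lambda)<\delta$, provided $\lambda\ge C\|g\|_p$ with $C$ large. Put $\phi_\lambda=\pi\circ\psi$. The formula $\pi((1-t)x+t\psi(x))$ gives the homotopy.

Let $x,y\in M_k$ with $|x-y|\le c$, where $c=c(M,p)$ is small. Join $\psi(x)$ to $\psi(y)$ by a curve $\gamma$ with $\int_\gamma w\le C\lambda|x-y|$. Its Euclidean length is less than $\delta$, so it stays in $U$. Hence
$$d(u(\phi_\lambda(x)),u(\phi_\lambda(y)))\le\int_{\pi\circ\gamma}g\le C\int_\gamma w\le C\lambda|x-y|.$$
We may assume that $G_\lambda$ is $c/3$-dense. Any two points of $M_k$ are then joined by a chain of boundedly many points of $M_k$ with steps at most $c$. This gives the estimate for $|x-y|>c$ as well. ∎

**Density.** If $p>m$, then $M_k=M$, and we put $u_\lambda=u\circ\phi_\lambda$. Under the hypotheses of Theorem 2, use Lemma 2.1 and $(F_{k+1}),\dots,(F_m)$ to extend $u\circ\phi_\lambda$ to a map $u_\lambda:M\to X$. In both cases $u_\lambda$ is $C\lambda$-Lipschitz and equals $u$ on $G_\lambda$.

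Regard $X$ as a subset of any Banach space. The difference $u-u_\lambda$ vanishes on the closed set $G_\lambda$, so $(g+C\lambda)1_{M\setminus G_\lambda}$ is an upper gradient of it. For large $\lambda$ we also have $\sup\|u_\lambda\|\le C(\|u\|_p+\lambda)$. Therefore
$$\|u-u_\lambda\|_{1,p}^p\le C\int_{M\setminus G_\lambda}\big(\|u(x)\|^p+g(x)^p+\|u\|_p^p+\lambda^p\big)\,dx,$$
which tends to zero by (7.1). This proves Theorem 1 and the first part of Theorem 2.

**The example in Theorem 2.** Let $\{x_i\}$ be dense in $\mathbb R^m$. Put $\beta(x)=1/(|x|\log(1/|x|))$ for $|x|<\frac12$, with $\beta(0)=\infty$, and $\beta=0$ elsewhere. Then $\beta\in L^m$. Choose $m-1<q<s<m$ and set
$$b=1+\sum_i2^{-i}\beta(\cdot-x_i),\qquad w=(\mathcal M(b^s))^{1/s},\qquad X=Z_w.$$
By Theorem 6.1, $X$ is Lipschitz $(m-2)$-connected. By the maximal theorem, $w\in L^m_{\rm loc}$. So (6.2) shows that the identity, defined almost everywhere, is a map $u\in W^{1,m}(\mathbb B^m,X)$.

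Since $w\ge b$, every nonconstant curve through a point $x_i$ has infinite $w$-length. Hence $X$ contains no $x_i$. A Lipschitz map $v:\mathbb B^m\to X$ is therefore a Lipschitz map into $\mathbb R^m$ whose image has empty interior. It follows that $\det Dv=0$ a.e., because at a point with invertible derivative a degree argument produces interior points of the image.

Embed $X$ in $\mathbb R^m\oplus_\infty\ell^\infty(X)$, using the inclusion in the first factor and the Kuratowski embedding in the second. This is isometric because $w\ge1$. If Lipschitz maps $v_j$ converged to $u$ in $W^{1,p}$, the derivatives of their first components would converge in measure to the identity matrix. This is impossible, since they are singular a.e. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 5.* We may assume that $u$ is nonconstant.

(a) Extend $u$ by reflections to the torus $\mathbb R^m/2\mathbb Z^m$. Take a lower semicontinuous upper gradient of norm at most $C\|g\|_p$, and apply Proposition 7.1 with $\lambda=C\|g\|_p$. The map $\phi_\lambda$ has degree one, so it is onto. Precompose $u\circ\phi_\lambda$ with the natural surjection from $[0,1]^m$ to the torus.

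(b) Let $\sigma(x)=2x/\max\{1,2|x|\}$. The continuous Sobolev map $u\circ\sigma$ is $2L$-Lipschitz on $\{|x|\ge\frac12\}$. So it has a lower semicontinuous upper gradient of norm at most $C(L+\|g\|_p)$ that equals $2L$ on $\{|x|\ge\frac34\}$. For $\lambda=C(L+\|g\|_p)$ with $C$ large, the corresponding set $G_\lambda$ contains $\mathbb S^{m-1}$. Take $\phi=\sigma\circ\phi_\lambda$. ∎

*Proof of Corollary 6.* David and Semmes [DS] proved that there are an $A_1$ weight $\omega$ on $\mathbb R^d$ and a continuous Sobolev map $z:\mathbb R^d\to\mathbb R^{n+1}$, whose image contains $E$, such that
$$|\nabla z|\le C\omega^{1/d},\qquad \omega\big(z^{-1}(B(y,r))\big)\le Cr^d\quad\text{for all }y,r.$$
By the reverse Hölder inequality, there is $p>d$ such that every cube $Q$, of side $\ell(Q)$, satisfies
$$\ell(Q)\,\langle|\nabla z|^p\rangle_Q^{1/p}\le C\omega(Q)^{1/d}.$$
By Corollary 5(a), $z(Q)$ is a $C\omega(Q)^{1/d}$-Lipschitz image of $[0,1]^d$.

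For each $x\in z^{-1}(B(y,r))$, choose a cube $Q_x$ centered at $x$ with $\omega(Q_x)=r^d$. Then $z(Q_x)\subset B(y,Cr)$, so a disjoint family of such cubes has at most $C$ members. Take a maximal disjoint family.

Intersecting cubes of equal $\omega$-measure have comparable sides. Thus fixed dilates of the chosen cubes cover $z^{-1}(B(y,r))$. Since $\omega$ is doubling, $E\cap B(y,r)$ is covered by boundedly many $Cr$-Lipschitz images of the unit cube. Place these parametrizations on separated subcubes of $[0,1]^d$, extend by McShane's theorem, and project to $\mathbb R^n$. ∎
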